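# The hitting time for Steiner systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix $q>r\ge2$ and reveal the $q$-subsets of an $n$-set in random order. We prove that, subject to the divisibility conditions, with high probability an $(n,q,r)$-Steiner system appears as soon as every $r$-set is covered. In particular, the sharp threshold for Steiner triple systems is $2\log n/n$. This proves two conjectures of Sah, Sawhney and Simkin, and the conjecture of Kang, Kelly, Kühn, Methuku and Osthus on the threshold for general Steiner systems.

## 1. Introduction

An *$(n,q,r)$-Steiner system* is a family of $q$-subsets of $[n]$ covering every $r$-subset exactly once. Call $n$ *admissible* if $\binom{q-i}{r-i}$ divides $\binom{n-i}{r-i}$ for $0\le i<r$. Keevash [13] proved that Steiner systems exist for all large admissible $n$; see also [7]. We ask when the random hypergraph $\mathbb G^{(q)}(n,p)$ contains one with high probability (whp).

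**Previous results.**

* For triple systems, $(q,r)=(3,2)$, Sah, Sawhney and Simkin [17] showed that $p=\exp(C(\log n)^{3/4})/n$ suffices. Kang, Kelly, Kühn, Methuku and Osthus [12] improved this to $C\log^2n/n$. The best known bound is $C\log n/n$ for a large constant $C$, due independently to Jain and Pham [9] and Keevash [14]. The constant $2$ and the hitting-time statement are Conjectures 1.6 and 1.7 of [17].
* In general, the threshold was conjectured in [12] to have order $n^{r-q}\log n$, extending a conjecture of Simkin [18] for $q=r+1$. Delcourt, Kelly and Postle [1] showed that $p=n^{-(q-6)/2}$ suffices for $r=2$. For $r\ge3$ the known bounds have the form $n^{-\varepsilon}$ [1, 18]. To our knowledge, even the exponent was unknown for every $(q,r)\ne(3,2)$ with $r\ge2$.
* For $r=1$ (Shamir's problem), the threshold is due to Johansson, Kahn and Vu [10] and the hitting time to Kahn [11].

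**New results.**

**Theorem 1.** *Fix $q>r\ge2$ and order the $q$-subsets of $[n]$ uniformly at random. As $n\to\infty$ through admissible values, whp the shortest initial segment that covers every $r$-set contains an $(n,q,r)$-Steiner system.*

**Corollary 2.** *Fix $q>r\ge2$ and $c\in\mathbb R$, and let $p=\big(\log\binom nr+c\big)/\binom{n-r}{q-r}$. Along admissible $n$,*
$$\mathbb P\big(\mathbb G^{(q)}(n,p)\text{ contains an }(n,q,r)\text{-Steiner system}\big)\to\exp(-\mathrm e^{-c}).$$
*In particular, for fixed $\varepsilon>0$ and $n\equiv1,3\pmod 6$, whp $\mathbb G^{(3)}(n,(2+\varepsilon)\log n/n)$ contains a Steiner triple system.*

The corollary follows from the theorem because the number of uncovered $r$-sets is asymptotically Poisson: its $j$th factorial moment tends to $\mathrm e^{-cj}$.

**Outline.** We cover most $r$-sets using the process shortly before the hitting time. We complete this partial system at random, so that the added part is $o(n^{r-q})$-spread. By the theorem of Frankston, Kahn, Narayanan and Park [5], the short remaining time then supplies a completion.

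The main task is to build an absorber inside a very sparse random family of $q$-sets. Such a family contains no bounded-size absorbing gadgets. We show by an entropy argument that the $r$-sets covered by a random packing, together with some added $q$-sets, reveal little about which $q$-sets were added (Section 3). So gadgets can be merged with the packing, and the union can be decomposed again with the gadget structure destroyed (Section 4). Section 5 finishes the proof.

Several ingredients have precedents. Randomly placed gadgets are used to improve spread in [1, 17], and the cancellation of signed cliques follows [13]. Lemma 4 is a one-sided variant of Marton's coupling [15]. Lemma 6(a) is a form of the Kaimanovich–Vershik inequality. Resampling from a posterior law appears in the proof of the spread lemma in [16]. Section 5 uses an edge vortex as in [12], regularity boosting as in [7], and a separate treatment of low degrees as in [11].

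## 2. Notation and tools

Implicit constants depend only on $q,r$ and other fixed constants, and $n$ is large. Put
$$k=\binom qr\ge3,\quad d=\binom{n-r}{q-r},\quad N=\binom nr,\quad \ell=\log n,\quad h=\frac{\ell}{\log\ell},\quad \rho=\mathrm e^{-h}.$$
Thus $\rho=n^{-o(1)}$, and $\rho$ is smaller than every fixed power of $1/\ell$.

An *edge* is an $r$-subset of $[n]$ and a *block* is a $q$-subset. Each edge lies in $d$ blocks, and two distinct edges lie in $O(d/n)$ common blocks. Let $\mathcal Q$ be the set of blocks and $\mathcal Q_p$ its binomial random subset. Two blocks *overlap* if they share an edge. A *packing* is a set of pairwise non-overlapping blocks.

A *graph* is a set of edges, identified with its indicator vector. We write $\Delta(G)$ for the largest number of edges of $G$ containing an $(r-1)$-set. A graph is *divisible* if, for all $i<r$, the number of its edges containing any $i$-set is a multiple of $\binom{q-i}{r-i}$.

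For $\Phi\in\mathbb Z^{\mathcal Q}$ and $R\subseteq[n]$, let
$$\partial\Phi(e)=\sum_{T\supseteq e}\Phi(T),\qquad \deg_\Phi(R)=\sum_{T\supseteq R}|\Phi(T)|,\qquad |\Phi|=\deg_\Phi(\emptyset).$$
This notation also applies to blocks, and to sets, multisets and tuples of blocks. A *decomposition* of a graph $G$ is a set $A$ of blocks with $\partial A=G$. For a nonnegative integer vector $Z$ on edges, let $\operatorname{col}(Z)=\sum_eZ(e)(Z(e)-1)$.

A random set $A$ is *$\sigma$-spread* if $\mathbb P(S\subseteq A)\le\sigma^{|S|}$ for all $S$. Besides Chernoff bounds, we use the following results.

**(T1)** [5] If $A\subseteq\mathcal Q$ is $\sigma$-spread and $p/(\sigma\ell)\to\infty$, then whp $\mathcal Q_p$ contains a possible value of $A$.

**(T2)** (A special case of the omni-absorber theorem of Delcourt and Postle [2].) There is $c_0$ such that, for large $n$ and every graph $X$ with $\Delta(X)\le n/c_0$, there is a graph $A$ disjoint from $X$ with the following properties. First, $\Delta(A)\le c_0\max\{\Delta(X),n^{1-1/r}\log n\}$. Second, $A\cup L$ has a decomposition for every divisible $L\subseteq X$, including $L=\emptyset$.

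**(T3)** (Nibble with reserves [3], as stated in [2].) There is $\xi\in(0,1/20]$ such that the following holds for large $D$. Let $G,G'$ be disjoint graphs. Consider a family of blocks, each either *inner* (all edges in $G$) or *outer* (one edge in $G$, the rest in $G'$). Suppose that, in this family:

* any two edges lie in at most $D^{19/20}$ common blocks;
* each edge of $G$ lies in between $D-D^{19/20}$ and $D$ inner blocks, and in at least $D^{1-\xi}$ outer blocks;
* each edge of $G'$ lies in at most $D$ blocks.

Then the family contains a packing covering $G$.

**(T4)** (Local lemma distribution [8], as stated in [1].) Consider bad events determined by independent variables. Suppose each has probability at most $p$ and shares variables with at most $1/(4p)$ others, where $p\le1/4$. If an event shares variables with $j$ bad events, then conditioning on no bad event multiplies its probability by at most $\mathrm e^{6pj}$.

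**(T5)** (Finner [4].) If events $\mathcal E_i$ are determined by independent variables, each of which affects at most $k$ events, then $\mathbb P(\bigcap\mathcal E_i)\le\prod\mathbb P(\mathcal E_i)^{1/k}$.

**(T6)** (Gottlieb [6].) The inclusion matrix of $r$-subsets against $q$-subsets of a $(q+r)$-set is invertible over $\mathbb R$.

We write $H$, $I$ and $\mathrm{KL}$ for entropy, mutual information and relative entropy. If $E$ is a random subset of a set of size $v=n^{O(1)}$, then comparison with the law proportional to $v^{-|E|}$ gives
$$H(E)\le O(\ell)\,\mathbb E|E|+1.\tag{1}$$

Call a graph $G$ *$y$-thin* if, for every edge $e$ and every $1\le j<k$, at most $y^jd$ blocks contain $e$ and at least $j$ edges of $G\setminus\{e\}$. Subgraphs of $y$-thin graphs are $y$-thin.

**Lemma 3.** *Let $x=n^{-o(1)}\le1$ and $P\sim\mathcal Q_p$ with $p\le x/d$.*

*(a) If $y\ge x$ and $G$ is $y$-thin, then $\mathbb P(P\text{ covers }G)\le(2y)^{|G|}$. If $|G|\le\sqrt n$, we may take $y=x$.*

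*(b) Whp the graph covered by $P$ is $\ell x$-thin and has $\Delta\le\ell xn$.*

*Proof.* (a) Use induction on $|G|$, and fix $e\in G$. If $P$ covers $G$, then for some $T\supseteq e$ we have $T\in P$, and $P$ covers the edges of $G$ outside $T$. These two events are independent. Sorting $T$ by its number $j$ of further edges in $G$ bounds the probability by
$$\sum_{j=0}^{k-1}y^jd\cdot\frac yd\cdot(2y)^{|G|-1-j}\le(2y)^{|G|}.$$
A graph with at most $\sqrt n$ edges is $x$-thin, because $O(d/\sqrt n)\le x^kd$.

(b) Fix $e$ and $j$. Let $Y$ count pairs $(T,G)$, where $T\supseteq e$ and $G$ is a set of $j$ other edges of $T$, all covered by $P$. Expand $Y^v$ with $v=\lceil\ell\rceil$. In a sequence of pairs, call a pair fresh if its block meets earlier blocks only in $e$. Fresh pairs have disjoint graphs, and a non-fresh pair has $O(vd/n)$ choices. By (a),
$$\mathbb EY^v\le\big(2^kd(2x)^j+O(vd/n)\big)^v=O(x^jd)^v.$$
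Hence $\mathbb P(Y>\ell x^jd)=n^{-\omega(1)}$, and a union bound gives thinness. The bound on $\Delta$ follows from Chernoff's inequality. ∎

Any random set $Y\subseteq\mathcal Q$ can be *generated from* independent uniform variables $u_T\in[0,1]$, as follows. Go through the blocks in a fixed order. Let $y_T$ be the conditional probability that $T\in Y$ given the previous decisions, and include $T$ if $u_T\le y_T$. Write $u[p]=\{T:u_T\le p\}$, which has law $\mathcal Q_p$.

**Lemma 4.** *Let $Y$ be generated from $u$, and let $p\le1/2$.*

*(a) $\mathbb E|u[p/2]\setminus Y|+\mathbb E|Y\setminus u[2p]|\le4\,\mathrm{KL}(Y\,\|\,\mathcal Q_p)$.*

*(b) Suppose $Y$ is the set of entries of a random tuple $S=(T_a)$ of fixed length. Let $\gamma_a:\mathcal Q\to[0,\infty)$ satisfy $\sum_a\gamma_a(T)\le p/\Lambda$ for all $T$, where $\Lambda>2\mathrm e$. Then*
$$\mathbb E|Y\setminus u[p/2]|\le\frac{J}{\log(\Lambda/2\mathrm e)},\qquad\text{where}\quad J=\sum_a\Big(\mathbb E\log\frac1{\gamma_a(T_a)}+\|\gamma_a\|_1\Big)-H(S).$$

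*Proof.* The relative entropy of Bernoulli laws satisfies $\mathrm{kl}(y\|x)\ge y\log(y/x)-y+x\ge0$.

(a) This inequality gives $(p/2-y)_++(y-2p)_+\le4\,\mathrm{kl}(y\|p)$. Take $y=y_T$, sum over $T$, and use the chain rule.

(b) Regard $S$ as a tuple of one-point sets. Then $J$ is its relative entropy with respect to a tuple of independent Poisson processes with intensities $\gamma_a$. The union of these processes contains the blocks $T$ independently, with probabilities $x_T\le p/\Lambda$. Data processing and the chain rule give $\sum_T\mathbb E\,\mathrm{kl}(y_T\|x_T)\le J$. Finally, $\mathrm{kl}(y_T\|x_T)\ge y_T\log(\Lambda/2\mathrm e)$ whenever $y_T\ge p/2$. ∎

## 3. A random packing hides added blocks

Fix a constant $K$. Give each block, independently and with the same law, one of these labels:

* a *colour* $j\in[K]$, each with probability $z=\Theta(\rho/d)$;
* $\mathsf b$, with probability at most $\rho^{1/2}/d$;
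* $\mathsf w$, with probability $w=\Theta(\rho^{3/4-k}/d)$;
* $0$ otherwise.

A block is *active* if its label is a colour or $\mathsf b$. Let $M_j$ be the set of blocks of colour $j$ that overlap no other active block. Put $X_j=\partial M_j$, and let $M=(M_1,\dots,M_K)$, viewed as a coloured packing.

Let $\mathcal F$ be the labelling obtained by relabelling every block of $M$ with $\mathsf w$. Call a block *available* in a labelling if it has label $\mathsf w$ and overlaps no active block. Given $\mathcal F$, the possible values of $M$ are exactly the coloured packings of blocks available in $\mathcal F$, and
$$\mathbb P(M=M^*\mid\mathcal F)=\frac{\zeta^{|M^*|}}{\Xi(\mathcal F)},\qquad \zeta=\frac zw=\Theta(\rho^{k+1/4}).\tag{2}$$
The normalising constant $\Xi(\mathcal F)$ is at least $1$.

**Lemma 5.** *If $T$ is a random block independent of the labels, then*
$$I(T;X_j+\partial T\mid\mathcal F)\le kh+O(\log\ell).$$
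*If $T$ always contains a fixed edge, the bound improves to $(k-1)h+O(\log\ell)$.*

*Proof.* Take $j=1$ and write $X=X_1$. Let $\mathcal F_1$ be the labelling in which only $M_1$ is relabelled. It determines $\mathcal F$, and the analogue of (2) holds for $M_1$ given $\mathcal F_1$.

*Posterior probabilities.* For a fixed block $T$, let $\pi_T=\mathbb P(T\in M_1\mid\mathcal F_1,X)$. Write $\mathbb P^T$ and $\mathbb E^T$ for conditioning on $T\in M_1$. Put $D=\rho^{-1/4}$ and $a=\mathbb E|M_1|=(1-o(1))z|\mathcal Q|$.

By (2), $H(M_1\mid\mathcal F_1)\ge a\log(1/\zeta)$. Each edge lies in $X$ with probability $ka/N=\Theta(\rho)$, so $H(X)\le ka(h+O(1))$. By subadditivity and symmetry,
$$a(\log D-O(1))\le H(M_1\mid\mathcal F_1,X)\le\sum_T\mathbb E\Big[\pi_T\log\frac{\mathrm e}{\pi_T}\Big]=a\,\mathbb E^T\log\frac{\mathrm e}{\pi_T}.$$
Thus $\mathbb E^T\log(D\pi_T)\le O(1)$.

If $\pi_T>0$, then either $T\in M_1$, or $T$ has label $\mathsf w$ and its edges are covered by other blocks of colour $1$. By Lemma 3(a),
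$$\mathbb E^T[1/\pi_T]=\frac{\mathbb P(\pi_T>0)}{\mathbb P(T\in M_1)}=O\Big(\frac{z+w\rho^k}{z}\Big)=O(D).$$
Since $\log^+x\le\log x+1/x$, we obtain
$$\mathbb E^T\log^+(D\pi_T)=O(1),\qquad\text{and so}\qquad\mathbb P^T(\pi_T>1/2)=O(1/h).\tag{3}$$

*A uniform block.* Let $T$ be uniform, let $Z=X+\partial T$, and let $\mu$ be the law of $X$ given $\mathcal F_1$. Mutual information is at most the average relative entropy from any reference law for the output. Use the equal mixture of $\mu$ and the law of $Z$ given $\mathcal F_1$. The latter gives $Z$ mass at least $\mu(X)/|\mathcal Q|$. Since $T$ is independent of $\mathcal F_1$,
$$I(T;Z\mid\mathcal F)\le I(T;Z\mid\mathcal F_1)\le\log2+\mathbb E\min\Big\{\log|\mathcal Q|,\ \log\frac{\mu(X)}{\mu(X+\partial T)}\Big\}.\tag{4}$$

Fix $T$. Let $\mathcal E$ be the event that $T$ has label $0$ and overlaps no active block, so $\mathbb P(\mathcal E)=1-O(\rho^{1/2})$. Changing the label of $T$ to $1$ maps $\mathbb P(\cdot\mid\mathcal E)$ to $\mathbb P^T$. The change adds exactly $T$ both to $M_1$ and to the set of blocks available in $\mathcal F_1$.

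Let $X$ and $\mu$ refer to the labelling before the change, and let $c(G)$ count decompositions of $G$ into blocks available before the change. After the change,
$$\pi_T=\frac{c(X)}{c(X)+c(X+\partial T)}.$$
Consequently
$$\frac{\mu(X)}{\mu(X+\partial T)}=\frac{c(X)}{\zeta\,c(X+\partial T)}=\frac{\pi_T}{\zeta(1-\pi_T)}.$$
This is $O(\rho^{-k}D\pi_T)$ when $\pi_T\le1/2$. By (3), the right side of (4) is at most $kh+O(1)+O(\ell/h)=kh+O(\log\ell)$.

*Other laws.* The quantity $I(T;X+\partial T\mid\mathcal F)$ is concave in the law of $T$ and invariant under permutations of $[n]$. So the uniform law maximises it. Likewise, among laws on the blocks through a fixed edge, the uniform one maximises it.

For uniform $T$, let $\mathbf e$ be a uniform edge of $T$. Since $\mathbf e$ lies in the support of $Z$, we have $I(\mathbf e;Z\mid\mathcal F)\ge\log N-\log(ka+k)=h-O(1)$. The second claim follows from
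$$I(T;Z\mid\mathbf e,\mathcal F)=I(T;Z\mid\mathcal F)-I(\mathbf e;Z\mid\mathcal F).\qquad∎$$

A *layer* is a tuple, of fixed and possibly zero length, of mutually independent random blocks. Different layers may depend on each other.

**Lemma 6.** *Let $S=(S_1,\dots,S_K)$ consist of layers with $O(s)$ entries in total, where $s\ge1$. Suppose $S$ is independent of the labels. Put $Z_j=X_j+\partial S_j$ and $Z=(Z_1,\dots,Z_K)$.*

*(a) $I(S_j;Z_j\mid\mathcal F)\le\sum_{T\in S_j}I(T;X_j+\partial T\mid\mathcal F)$.*

*(b) If $\mathbb E\operatorname{col}(\sum_j\partial S_j)=O(\rho s)$, then $\mathbb E\operatorname{col}(\sum_jZ_j)=O(\rho s)$ and $I(S;Z\mid\mathcal F)=O(sh)$.*

*Proof.* Everything is conditional on $\mathcal F$, which we omit from the entropies.

(a) Apply the chain rule to the entries of $S_j$. In each term, the earlier entries can be subtracted from $Z_j$. The later entries are independent added noise, which cannot increase the information.

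(b) The first claim holds because $\sum_jX_j$ is a graph, independent of $S$, containing each edge with probability $O(\rho)$.

Given $(\mathcal F,Z)$, draw $(M'_j,S'_j)$ from the law of $(M_j,S_j)$ given $(\mathcal F,Z_j)$, independently for each $j$. Then $(\mathcal F,M'_j,S'_j)$ has the law of $(\mathcal F,M_j,S_j)$, and $Z_j=\partial M'_j+\partial S'_j$. Hence
$$H(Z)+\sum_j\big(H(S_j\mid Z_j)+H(M_j\mid X_j)\big)=H(M',S')\le H(M')+\sum_jH(S_j).\tag{5}$$

Delete from $M'$ every block containing an edge $e$ with $\sum_jZ_j(e)\ge2$. This deletes $O(\rho s)$ blocks in expectation and leaves a coloured packing $M''$ of available blocks. Comparison with the law (2) gives
$$H(M'')\le\mathbb E|M''|\log(1/\zeta)+\mathbb E\log\Xi\le H(M),$$
because $\mathbb E|M''|\le\mathbb E|M|$. By (1),
$$H(M')\le H(M)+O(s)\le H(X_1,\dots,X_K)+\sum_jH(M_j\mid X_j)+O(s).$$
Substituting in (5),
$$I(S;Z)=H(Z)-H(X_1,\dots,X_K)\le\sum_jI(S_j;Z_j)+O(s).$$
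This is $O(sh)$ by (a) and Lemma 5. ∎

## 4. The absorber

**Theorem 7.** *Fix $0<b<1/r$. There is a probability space carrying independent sets $P\sim\mathcal Q_{p_P}$ and $W\sim\mathcal Q_{p_W}$ and a packing $\mathcal M\subseteq P$, with*
$$p_P\le\ell^5\rho/d,\qquad p_W\le\ell^5\rho^{3/4-k}/d,$$
*such that the following holds whp. For every divisible graph $L$ disjoint from $\partial\mathcal M$ with $\Delta(L)\le n^{1-b}$, the graph $L\cup\partial\mathcal M$ has a decomposition contained in $P\cup W$.*

We will write $L=\partial\Phi$ for a signed vector $\Phi$ and shrink $\Phi$ repeatedly. Put
$$\beta=\frac b{2r},\qquad m=n^{1-\beta},\qquad\theta=n^{-\beta/2}.$$
Call $\Phi$ *$\lambda$-bounded* if $\deg_\Phi(R)\le\lambda m^{r-|R|}$ whenever $|R|<r$. Throughout, $1\le\lambda\le n^{\beta/2}$, so $\lambda m/n\le\theta$.

### 4.1 Randomising a signed decomposition

Call a layer $(T_a)$ *diffuse* if $\sum_a\mathbb P(T_a=T)=O(\theta/d)$ for every block $T$. Call it *pinned* if there are distinct fixed edges $e_a\subseteq T_a$ and $\mathbb P(T_a=T)=O(1/d)$ for all $a$ and $T$.

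**Lemma 8.** *There is $K=K(q,r)$ with the following property. Let $\Phi$ be $\lambda$-bounded, suppose that $L=\partial\Phi$ is a graph, and put $s=|\Phi|$. Then there are layers $Q^-_1,\dots,Q^-_K,Q^+_1,\dots,Q^+_K$ with $O(s)$ entries in total such that:*

1. *$L+\sum_j\partial Q^-_j=\sum_j\partial Q^+_j$ always;*
2. *each $Q^-_j$ is diffuse, and each $Q^+_j$ is diffuse or pinned;*
3. *$\mathbb E\deg_{Q_j^\pm}(R)=O(\lambda m^{r-|R|})$ for $|R|<r$, and whp every layer is $O(\lambda)$-bounded;*
4. *$\mathbb E\operatorname{col}(\sum_j\partial Q_j^-)=O(\theta s)$.*

*Proof.* *A gadget.* Take a $q$-set $F$. For each edge $e\subseteq F$ take a $q$-set $T_e$ with $T_e\cap F=e$, the sets $T_e\setminus e$ being pairwise disjoint. Let $V_0=\bigcup_eT_e$. The graph $\sum_e\partial T_e-\partial F$ is divisible. Apply (T2) to the complete graph on $V_0$, inside a vertex set of large constant size. We obtain packings $\mathcal A,\mathcal B$ with
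$$\partial F=\sum_e\partial T_e+\partial\mathcal B-\partial\mathcal A.\tag{6}$$
Blocks of $\mathcal A$ meet $F$ in fewer than $r$ vertices. Blocks of $\mathcal B$ meet $V_0$ in fewer than $r$ vertices.

*A template.* Regard $\Phi$ as $s$ signed blocks. On each, place a copy of the gadget, with that block as $F$ and with new vertices outside $[n]$ for the rest.

For each edge $e$, pair every negative block containing $e$ with a different positive block containing $e$. This leaves $L(e)$ positive blocks unpaired. For each pair, identify the two copies of $T_e\setminus e$. Every new vertex now lies in at most two gadgets.

Sum (6) with signs. The paired copies of $T_e$ cancel, leaving $L+\partial\mathcal T^-=\partial\mathcal T^+$, where:

* $\mathcal T^-$ consists of the copies of $\mathcal A$ in positive gadgets and of $\mathcal B$ in negative gadgets;
* $\mathcal T^+$ consists of the other copies of $\mathcal A$ and $\mathcal B$, and one copy of $T_e$ for each $e\in L$.

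The family $\mathcal T^-$ is a packing. Indeed, two positive gadgets share only vertices of $[n]$, and a negative gadget meets other gadgets only inside its copy of $V_0$.

*A random embedding.* Call two new vertices adjacent if they share a gadget. This adjacency graph has bounded degree, so we may colour it properly with $O(1)$ colours. Give each new vertex an independent uniform ordering of $[n]$. Fix $[n]$ pointwise and process the colour classes in turn. Map each new vertex to the first element of its ordering that is not the image of an already placed vertex in one of its gadgets.

The map is injective on every gadget, so it preserves the identity. Any $i$ given new vertices receive prescribed images with probability at most $(2/n)^i$.

The image of a vertex depends only on orderings within bounded distance. Every template block contains a new vertex, and each new vertex lies in $O(1)$ blocks. So the images of the blocks of $\mathcal T^-$ and of $\mathcal T^+$ can be split into $O(1)$ layers, in each of which the entries depend on disjoint sets of orderings. Put the blocks $T_e$ in separate layers, which are then pinned. This proves (1) of the lemma.

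*Estimates.* Call the intersection of a template block with $[n]$ its root. At most $O(\deg_\Phi(R))$ template blocks have a root containing $R$. Blocks other than the $T_e$ have roots of size less than $r$, so the expected number of them mapped to a given block $T$ is
$$O\Big(\sum_{R\subseteq T,\ |R|<r}\lambda m^{r-|R|}n^{|R|-q}\Big)=O(\theta/d).$$
This proves the second property. Similarly,
$$\mathbb E\deg_{Q_j^\pm}(R)=O\Big(\sum_{R'\subseteq R}\lambda m^{r-|R'|}n^{|R'|-|R|}\Big)=O(\lambda m^{r-|R|}),$$
and Chernoff's inequality gives the third.

For the fourth, consider pairs of blocks of $\mathcal T^-$. For pairs with no common new vertex, the probability bounds multiply. So they contribute $O(s\cdot d\cdot\theta/d)$ overlapping pairs in expectation. There are $O(s)$ other pairs. Each overlaps only if two of its vertices receive the same image, which has probability $O(1/n)$. ∎

### 4.2 One round of absorption

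Take $K$ from Lemma 8. A *unit* consists of independent sets
$$C,U_1,\dots,U_K\sim\mathcal Q_{\rho/d},\qquad W_0,W_1,\dots,W_K\sim\mathcal Q_{\rho^{3/4-k}/d}.$$
Call $C,U_1,\dots,U_K$ its *sparse sets*. Take a sequence of independent units, divided into $\lceil\ell\rceil$ *rounds* of $\lceil\ell^3\rceil$ units each. Let $P$ be the union of all sparse sets, and $W$ the union of all the other sets. These have the laws required in Theorem 7.

A member of $C$ is *retained* if it overlaps no other member of $C$ and no member of a sparse set of an earlier unit. A member of $U_j$ is *retained* if it overlaps no other member of any sparse set of its own or an earlier unit. Occurrences of one block in different sets count as different, overlapping members. The retained blocks form a packing $\mathcal M$.

**Lemma 9.** *There is a constant $C_0$ such that whp the following holds for every round, every $\lambda\in[1,n^{\beta/2}]$, and every $\lambda$-bounded $\Phi$ for which $L=\partial\Phi$ is a graph. There are a set $A^-$ of blocks retained in that round, a multiset $A^+$ of blocks of $P\cup W$, and a $C_0\lambda$-bounded $\Phi'$ with*
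$$L+\partial A^-=\partial A^++\partial\Phi',\qquad\partial\Phi'\ge0,\qquad|\Phi'|\le\frac{|\Phi|}{\sqrt{\log\ell}}.\tag{7}$$

*Proof.* Fix a round and $\Phi$ with $s=|\Phi|\ge1$, and take $\lambda\ge1$ minimal. There are at most $(2n^q)^s$ vectors of size $s$. So it suffices to show that the conclusion fails with probability at most $\mathrm e^{-\kappa}$, where $\kappa=(q+1)s\ell$.

Suppose not. Let $\nu$ be the law of all the units conditioned on failure. Its relative entropy from the original law is at most $\kappa$. By the chain rule, some unit of the round has expected relative entropy at most $\kappa/\ell^3=O(s/\ell^2)$, conditional on the earlier units. From now on, $C,U_j,W_j$ refer to this unit.

We will generate a sample of $\nu$ together with objects that satisfy the conclusion with positive probability. This is a contradiction.

**Step 1: recovering the model of Section 3.** Let $P_0$ be the union of the sparse sets of earlier units. Under the original law it is binomial, with density $O(\ell^4\rho/d)$. Generate it under $\nu$. Lemma 4(a) gives a binomial set $B$ of twice that density with $\mathbb E|P_0\setminus B|\le4\kappa$. Sample the earlier units given $P_0$, and let $\Pi$ consist of these units and $B$.

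We will generate $C,W_0,U_1,\dots,U_K,W_1,\dots,W_K$ in this order. Each is generated from fresh uniform variables $u$, according to its $\nu$-law given the earlier units and its predecessors in this list. For such a set $Y$, of original density $p$, put $\underline Y=u[p/2]$ and $\overline Y=u[2p]$. Call the blocks of $\underline Y\setminus Y$ and $Y\setminus\overline Y$ *defects*. By Lemma 4(a) and the chain rule,
$$\mathbb E(\text{total number of defects})=O(s/\ell^2).\tag{8}$$

Generate $C$ and $W_0$ now. Label each block by the first rule that applies:

* $\mathsf b$, if it lies in $B\cup(\overline C\setminus\underline C)$;
* an independent uniform colour, if it lies in $\underline C$;
* $\mathsf w$, if it lies in $\underline{W_0}$;
* $0$ otherwise.

These labels have exactly a law of the kind in Section 3, with active set $B\cup\overline C$. Define $M_j,X_j,\mathcal F$ as there. Given $\Pi$, the labels are still independent, and outside $B$ the ratio $z/w$ is unchanged. So (2) also holds given $(\Pi,\mathcal F)$. That is, $M$ is independent of $\Pi$ given $\mathcal F$.

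For $j\in[K]$, let $E_j$ be the set of blocks of $M_j$ that are not retained members of $C$. Let $E_0$ be the set of blocks labelled $\mathsf w$ in $\mathcal F$ that are not in $C\cup W_0$.

Every block of $E_0$ is a defect. A block of $E_j$ is a defect, overlaps a defect, or overlaps a block of $P_0\setminus B$. Any block overlaps at most $k$ blocks of $M$. Given $\Pi$, a fixed block overlaps $O(\rho)$ blocks of $\underline C$ in expectation. Thus $E=(E_0,\dots,E_K)$ has expected size $O(s/\ell^2+\rho\kappa)$, and (1) gives $H(E)=O(s)$.

Put $\mathcal G=(\Pi,\mathcal F,E)$. By the definition of $E$:

> $(*)$ Every value of $M_j$ that is possible given $\mathcal G$ is a packing containing $E_j$. Its other blocks have label $\mathsf w$ in $\mathcal F$ and avoid $E_0$, so they lie in $C\cup W_0$.

The *reference experiment* consists of $(\mathcal G,M)$ and an independent copy of the layers $Q_j^\pm$ from Lemma 8. Let $S$ be any collection of these layers, and $Z$ any function of $(S,M)$. Then
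$$I(S;Z\mid\mathcal G)\le I(S;Z\mid\Pi,\mathcal F)+H(E)=I(S;Z\mid\mathcal F)+O(s).\tag{9}$$

**Step 2: finding the negative layers among retained blocks.** In the reference experiment, let
$$V_j=(\mathcal G,\ X_1+\partial Q_1^-,\dots,X_j+\partial Q^-_j,\ X_{j+1},\dots,X_K).$$
By data processing, (9) and Lemma 6(b),
$$I(Q_j^-;V_{j-1})\le I(Q_1^-,\dots,Q^-_{j-1};V_{j-1})=O(sh).\tag{10}$$

In our construction, start with $\hat V_0=(\mathcal G,X_1,\dots,X_K)$. For $j=1,\dots,K$, draw $S^-_j$ from the reference law of $Q^-_j$ given $V_{j-1}=\hat V_{j-1}$. Obtain $\hat V_j$ by adding $\partial S_j^-$ to $X_j$. Note that we condition only on $\hat V_{j-1}$, and not on the earlier layers themselves. By induction,
$$(\hat V_{j-1},S_j^-)\text{ has the law of }(V_{j-1},Q_j^-).$$
In particular, $\hat V_K$ has the law of $V_K$. Also, each $S_j^-$ has the law of $Q^-_j$ and is independent of $\mathcal G$.

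We generate the set of entries of $S_j^-$ from the *same* uniform variables as $U_j$, and then choose the tuple given this set using fresh randomness. Apply Lemma 4(b) conditionally on $\hat V_{j-1}$, with $\gamma_a$ the unconditional law of the $a$th entry. As the layer is diffuse, we may take $\Lambda=n^{\beta/3}$. As its entries are independent, $\mathbb EJ=I(Q_j^-;V_{j-1})+O(s)$. By (10), the expected number of distinct entries of $S_j^-$ outside $\underline{U_j}$ is
$$O(sh/\ell)=O(s/\log\ell).\tag{11}$$

Let $S^-$ be the multiset of all entries of $S_1^-,\dots,S_K^-$. Call an entry of $S_j^-$ *good* if it is a retained member of $U_j$ and overlaps neither $M$ nor another entry of $S^-$. Let $\Phi^-$ be the multiset of entries that are not good. We claim that
$$\mathbb E|\Phi^-|=O(s/\log\ell).\tag{12}$$

First discard the entries that overlap $M$ or another entry. There are at most $\operatorname{col}(\partial M+\partial S^-)$ of them. This is a function of $\hat V_K$, so its expectation is $O(\rho s)$ by Lemma 6(b).

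Next discard the entries that overlap an active block outside $M$, or a block of $P_0\setminus B$. These blocks are determined by $\mathcal G$, and each $S_j^-$ is diffuse and independent of $\mathcal G$. So we discard $O(\rho^{1/2}s+\theta\kappa)$ entries in expectation.

The remaining entries form a packing and overlap no block of $P_0\cup\overline C$. A remaining entry of $S^-_j$ is therefore good unless one of the following holds.

* It lies outside $\underline{U_j}$. This case is bounded by (11).
* It is a defect or overlaps one. Each defect accounts for at most $k$ remaining entries, so (8) applies.
* For some $i$, it overlaps a block of $\overline{U_i}$ that is not an entry of $S_i^-$.

For the last case, condition on $\hat V_0,S_1^-,\dots,S_K^-$. If $T$ is not an entry of $S^-_i$, then its uniform variable in the $i$th step is uniform on an interval $(y_T,1]$. So $T\in\overline{U_i}$ with conditional probability at most $2\rho/d$. This case thus contributes $O(\rho s)$, and (12) follows.

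**Step 3: decomposing the union again.** The pair $(\mathcal G,\partial M+\partial S^-)$ is a function of $\hat V_K$. So it has the reference law of $(\mathcal G,\partial M+\sum_j\partial Q_j^-)$. Given its value, draw $(Z_1,\dots,Z_K)$ from the corresponding reference conditional law of $(X_j+\partial Q_j^+)_{j\in[K]}$. By Lemma 8,
$$\sum_jZ_j=L+\partial M+\partial S^-.$$

For $j=1,\dots,K$, draw $(S_j^+,M'_j)$ from the reference law of $(Q^+_j,M_j)$ given $\mathcal G$ and $X_j+\partial Q^+_j=Z_j$. Generate the set of entries of $S_j^+$ first, from the same uniform variables as $W_j$. Then $S_j^+$ has the law of $Q_j^+$. Writing $M'=\sum_jM'_j$ and $S^+=\sum_jS_j^+$ as multisets, we have
$$L+\partial M+\partial S^-=\partial M'+\partial S^+.\tag{13}$$
Finally, sample the later units from their conditional $\nu$-law.

We claim that, for each $j$,
$$\mathbb E\#\{\text{entries of }S_j^+\text{ outside }W_j\}=O(s/\log\ell).\tag{14}$$
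A diffuse or pinned layer has $O(s/d)$ repeated entries in expectation. By (8), it therefore suffices to count distinct entries outside $\underline{W_j}$. We apply Lemma 4(b) conditionally on $(\mathcal G,Z_j)$.

For a diffuse layer, Lemmas 5 and 6(a) and (9) give $I(Q_j^+;X_j+\partial Q_j^+\mid\mathcal G)=O(sh)$. The argument for (11) then applies.

For a pinned layer with $s_j$ entries, define
$$\gamma_a(T)=\frac{\rho^{1-k}}d\,\mathbf 1\big[e_a\subseteq T\text{, and }Z_j(e)>0\text{ for every edge }e\subseteq T\big].$$
The edges $e_a$ are distinct, so $\sum_a\gamma_a(T)\le k\rho^{1-k}/d$. Hence we may take $\Lambda=\rho^{-1/4}/k$.

We estimate $\mathbb E\|\gamma_a\|_1$ in the reference experiment. By Lemma 3(a), in expectation $O(\rho^{k-1}d)$ blocks through $e_a$ have all their other edges in $X_j$. By Lemma 8, the expected number having another edge covered by $Q_j^+$ is
$$O\Big(\sum_{R\subsetneq e_a}\lambda m^{r-|R|}n^{q-2r+|R|}\Big)=O(\theta d).$$
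Thus $\mathbb E\|\gamma_a\|_1=O(1)$.

The $a$th entry always satisfies $\log(1/\gamma_a(T_a))=\log d-(k-1)h$. Its unconditional entropy is at least $\log d-O(1)$. The second bound of Lemma 5, with Lemma 6(a) and (9), gives
$$H(S_j^+\mid\mathcal G,Z_j)\ge s_j\big(\log d-(k-1)h\big)-O(s\log\ell).$$
So $\mathbb EJ=O(s\log\ell)$, and Lemma 4(b) gives the bound $O(s\log\ell/h)$. This proves (14).

**Step 4: the new error.** By $(*)$, the sets $E_1,\dots,E_K$ occur on both sides of (13). Cancel them. Let $A^-$ consist of the rest of $M$ and the good entries of $S^-$. This is a set of blocks retained in our unit. Let $A^0$ be the multiset consisting of the rest of $M'$ and all of $S^+$. Then
$$L+\partial A^-+\partial\Phi^-=\partial A^0.$$

Let $\Phi^+$ consist of the entries counted in (14) and all members of $A^0$ that overlap $\Phi^-$. Put $A^+=A^0-\Phi^+$ and $\Phi'=\Phi^+-\Phi^-$. By $(*)$, all blocks of $A^+$ lie in $P\cup W$. The identity in (7) holds by construction.

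On an edge not covered by $\Phi^-$, clearly $\partial\Phi'\ge0$. On an edge covered by $\Phi^-$, we have $\partial A^+=0$, so $\partial\Phi'=L+\partial A^-\ge0$.

Since $\partial A^0\le2+\partial\Phi^-$, at most $3k|\Phi^-|$ members of $A^0$ overlap $\Phi^-$. By (12) and (14), $\mathbb E|\Phi'|=O(s/\log\ell)$. So the size bound in (7) holds whp by Markov's inequality.

It remains to check boundedness. By Lemma 8, whp every $S_j^\pm$ is $O(\lambda)$-bounded. Fix $R$ with $|R|<r$. We must count the blocks of $M'$ that contain $R$ and share an edge $e$ with $S^-$. Those with $e\supseteq R$ number at most $Kk\deg_{S^-}(R)$, since each $M_j'$ is a packing.

For the others, fix $j$ and an $O(\lambda)$-bounded value of $S_j^-$. The number of blocks containing both $R$ and an edge $e\not\supseteq R$ covered by $S_j^-$ is
$$O\Big(\sum_{R'\subsetneq R}\lambda m^{r-|R'|}n^{q-r-|R|+|R'|}\Big)=O\big(\lambda m^{r-|R|}n^{-\beta}d\big).$$
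Every block of $M'$ has a nonzero label. The set of blocks with nonzero labels is binomial with density $n^{o(1)}/d$. It is determined by $\mathcal F$, so it is independent of $S_j^-$. By Chernoff's inequality, with probability $1-\mathrm e^{-\Omega(m)}$ it contains at most $\lambda m^{r-|R|}$ of the blocks just counted.

A union bound over $R$ and $j$ shows that $\Phi'$ is whp $C_0\lambda$-bounded, for a suitable constant $C_0$. All estimates are uniform in $\Phi$. So the conclusion holds with positive probability under $\nu$, which is the required contradiction. ∎

*Proof of Theorem 7.* Assume the conclusion of Lemma 9, and let $L$ be given. Apply (T2) with $X=L$. Let $\Phi_0$ be a decomposition of $A\cup L$ minus a decomposition of $A$. Then $\partial\Phi_0=L$. For $|R|<r$ we have $\deg_{\Phi_0}(R)=O(n^{r-|R|-b})$, so $\Phi_0$ is $1$-bounded.

Apply Lemma 9 in successive rounds. After $i$ rounds,
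$$L+\partial(A_1^-+\dots+A_i^-)=\partial(A_1^++\dots+A_i^+)+\partial\Phi_i.$$
The left side is a graph and $\partial\Phi_i\ge0$, so $\partial\Phi_i$ is a graph. Also $\Phi_i$ is $C_0^i$-bounded, and $|\Phi_i|\le n^r(\log\ell)^{-i/2}$.

Hence $\Phi_i=0$ for some $i=O(\ell/\log\log\ell)$. Until then $C_0^i=n^{o(1)}$, so the lemma keeps applying. The blocks of $A_1^+,\dots,A_i^+$, together with the blocks of $\mathcal M$ outside $A_1^-,\dots,A_i^-$, decompose $L\cup\partial\mathcal M$. ∎

## 5. Proof of Theorem 1

### 5.1 Setup

Take $\xi$ from (T3). Put $\varepsilon=\xi/(10k)$ and $b=2^{-(q+r+3)}$, and let $\eta>0$ be a sufficiently small constant.

Give the blocks independent uniform arrival times in $[0,1]$, and let $\mathcal H_p$ be the set of blocks that have arrived by time $p$. Let $\tau$ be the first time at which every edge is covered. Put
$$g=\ell^{1-\varepsilon},\qquad p_*=\frac{\log N-g}d,\qquad p_\pm=\frac{\log N\pm\log\ell}d.$$
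By the Poisson limit noted after Corollary 2, whp $p_-<\tau\le p_+$.

An edge is *low* if it lies in fewer than $g$ blocks of $\mathcal H_{p_*}$. The earliest block containing a low edge is *special*. All special blocks lie in $\mathcal H_\tau$. Let $\Sigma$ be the graph they cover. Let $\mathcal D$ consist of the set $\mathcal H_{p_*}$ and the arrival times of all blocks containing a low edge.

We use auxiliary randomness, independent of the process. Take $P,W,\mathcal M$ from Theorem 7 and put $\Gamma=\partial\mathcal M$. By Lemma 3(b), whp
$$\Gamma\text{ is }\ell^6\rho\text{-thin},\qquad\Delta(\Gamma)\le\ell^6\rho n.\tag{15}$$

Let $\alpha_1=\ell^{-4\varepsilon}$ and $\alpha_{i+1}=\alpha_i^{1+\varepsilon}$. Stop at the first index $t$ with $\alpha_t\le n^{-2b}$, so that $\alpha_t\ge n^{-3b}$. Put $\alpha_0=1-\sum_{i=1}^t\alpha_i$. Independently give each edge *level* $i$ with probability $\alpha_i$, and independently *mark* it with probability $\eta$. Let $G_i$ be the set of edges of level $i$ outside $\Gamma$, and let $G_i'$ be its marked part.

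The graphs $G_i$, $G_i'$ and $G_i\setminus G_i'$ have *nominal densities* $\alpha_i$, $\eta\alpha_i$ and $(1-\eta)\alpha_i$. By (15) and Chernoff's inequality, whp:

> **(E)** Take at most $2^{q+r}$ distinct $(r-1)$-sets, and assign one of these graphs to each. The number of vertices extending every set to an edge of its assigned graph is $(1\pm1/\ell)n$ times the product of the nominal densities.

All these counts exceed $\sqrt n$. Adding vertices one at a time, (E) determines the number of extensions of an edge or block to a clique on at most $q+r$ vertices, with new edges in prescribed graphs, up to a factor $1+O(1/\ell)$. This remains true after deleting $n^{o(1)}$ edges.

### 5.2 Covering level zero inside the process

**Lemma 10.** *Whp $|\Sigma|\le\exp(\ell^{1-\varepsilon/2})$, $\Sigma\cap\Gamma=\emptyset$, and there is a packing $A_0$, consisting of all special blocks and some blocks of $\mathcal H_{p_*}$, with*
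$$G_0\subseteq\partial A_0\subseteq G_0\cup G_1'\cup\Sigma.$$

*Proof.* Whp every edge lies in $O(\ell)$ blocks of $\mathcal H_{p_+}$, and any two edges lie in $O(1)$ common blocks of $\mathcal H_{p_+}$. Define distance between edges by calling them adjacent if they lie in a common block of $\mathcal H_{p_+}$.

*Low edges.* An edge is low with probability at most $N^{-1}\exp(O(g\log\ell))$, even if we ignore $O(d/n)$ specified blocks through it. Markov's inequality gives the bound on $|\Sigma|$. The graph $\Gamma$ is independent of $\Sigma$ and contains each edge with probability at most $\ell^5\rho$. So whp they are disjoint.

The expected number of pairs of low edges at distance at most $2$ is at most $N\ell^{O(1)}(n^{o(1)}/N)^2=o(1)$. To see this, fix the connecting blocks, and ignore them and all blocks containing both edges. The two remaining degrees are independent. Hence whp the special blocks form a packing.

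*Irregular edges.* Fix auxiliary data satisfying (E). For an edge $e$, let $x(e)$ count the blocks of $\mathcal H_{p_*}$ through $e$ whose other edges all lie in $G_0$. Define $y(e)$ in the same way with $G_1'$. These variables are binomial, with means $D+O(1)$ and $\Theta(\ell^{1-4\varepsilon(k-1)})$ respectively, where
$$D=\alpha_0^{k-1}p_*d=\log N-O(g).$$
Call $e$ *irregular* if $|x(e)-D|>\ell^{0.6}$ or $y(e)<\ell^{1-4k\varepsilon}$. Low edges are irregular. An edge is irregular with probability $\exp(-\Omega(\ell^{0.2}))$, even given that $O(1)$ specified blocks through it lie in $\mathcal H_{p_+}$.

We claim that whp no edge has $v=\lceil\ell^{0.9}\rceil$ irregular edges within distance $2$. Otherwise, some family of at most $2v$ blocks of $\mathcal H_{p_+}$, connected under overlap, covers $v$ irregular edges. At least $v/2$ of these edges lie in at most $4k$ blocks of the family.

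There are at most $n^q(\mathrm ekd)^j$ connected families of $j$ blocks, each present with probability $p_+^j$. There are $2^{O(v)}$ choices for the $\lceil v/2\rceil$ edges. By (T5), the total probability is at most
$$n^q\,\ell^{O(v)}\exp(-\Omega(v\ell^{0.2}))=o(1).$$

*Two further degree bounds.* Whp every edge that is not low has $x(e)\ge g/2$. Indeed, the number of blocks of $\mathcal H_{p_*}$ through $e$ not counted by $x(e)$ is independent of $x(e)$, and has mean $O(\alpha_1\ell)$. The probability that $x(e)<g/2$ and this number exceeds $g/2$ is at most
$$N^{-1}\,O(\ell^{\varepsilon})^{g/2}\cdot O(\ell^{-3\varepsilon})^{g/2}=o(1/N).$$

Also, whp each edge of $G_1'$ lies in at most $D$ blocks of $\mathcal H_{p_*}$ having one edge in $G_0$ and the rest in $G_1'$. This follows from Chernoff's inequality, since $k\ge3$ makes the mean $O(\alpha_1\ell)=o(\ell)$.

*The packing.* Start with the special blocks. For each irregular edge $e\in G_0$ not yet covered, add a block counted by $x(e)$ that overlaps no block chosen so far. By the claim and the codegree bound, at any time only $O(v)$ blocks of $\mathcal H_{p_*}$ through an uncovered edge overlap chosen blocks. Since $v=o(g)$, this procedure succeeds.

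Now apply (T3) to the uncovered parts of $G_0$ and $G_1'$, using the blocks of $\mathcal H_{p_*}$ and the degree parameter $D+\ell^{0.6}$. Each uncovered edge of $G_0$ lies in at least $D-O(v)$ inner blocks and at least $\ell^{1-4k\varepsilon}-O(v)$ outer blocks. So the hypotheses hold, and the resulting packing completes $A_0$. ∎

### 5.3 Covering the other levels

**Lemma 11.** *Assume (E) and $|\Sigma|\le\exp(\ell^{1-\varepsilon/2})$. Let $1\le i<t$, and let $G$ satisfy $G_i\setminus(G_i'\cup\Sigma)\subseteq G\subseteq G_i$. Put $G'=G'_{i+1}\setminus\Sigma$. Then there is an $(8\alpha_i^{1/2-k}/d)$-spread random packing $A_i$ with $G\subseteq\partial A_i\subseteq G\cup G'$.*

*Proof.* Write $\alpha=\alpha_i$, $x_0=\alpha^{1-k}/d$ and $k'=\binom{q+r}r$. Define inner and outer blocks as in (T3).

*Weights.* For $e\in G$, let $c_e=1-x_0\cdot\#\{\text{inner blocks through }e\}$, and let $\mathcal Y_e$ be the set of $(q+r)$-cliques of $G$ containing $e$. By (E), $|c_e|\le k\eta$ and $|\mathcal Y_e|=\Theta(\alpha^{k'-1}n^q)$. Also, each inner block lies in $O(\alpha^{k'-k}n^r)$ such cliques. These implicit constants do not depend on $\eta\le1/2$.

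By (T6), for $Y\in\mathcal Y_e$ there is a real function $\psi_{e,Y}=O(1)$ on the blocks inside $Y$ with $\partial\psi_{e,Y}=\mathbf 1_e$. Give each inner block the weight
$$x(T)=x_0+\sum_{e\in G}\frac{c_e}{|\mathcal Y_e|}\sum_{Y\in\mathcal Y_e}\psi_{e,Y}(T).$$
The inner weights at each edge of $G$ sum to exactly $1$. The correction term is $O(\eta x_0)$, so $0\le x(T)\le2x_0$ for small $\eta$.

Give each outer block weight $x_0$. By (E), the outer weights sum to $\Theta(\alpha^{\varepsilon(k-1)})$ at each edge of $G$, and to $O(\alpha^{\varepsilon(k-2)})=o(1)$ at each edge of $G'$.

*Sampling.* Put $D=\alpha^{-1/2}\ge\ell^{2\varepsilon}$ and $D'=\max\{D,\ell^4\}$. Keep each inner or outer block independently with probability $D'x(T)$. Whp the inner and outer degrees of every edge are within $D'^{2/3}$ of their means. Whp all codegrees are $O(1)$, since their means are at most $n^{-1/2}$. Condition on these events. This multiplies probabilities by at most $2$.

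If $D'>D$, keep each surviving block with probability $D/D'$. Condition on no inner or outer degree differing from its new mean by more than $D^{2/3}$. Each bad event has probability $\exp(-\Omega(D^{1/3}))=\ell^{-\omega(1)}$ and shares variables with $O(\ell^4)$ others. By (T4), this conditioning multiplies the probability of keeping a set $S$ by at most $2^{|S|}$.

The resulting family is $8Dx_0$-spread. Each edge of $G$ has inner degree $D\pm2D^{2/3}$ and outer degree $\Theta(D^{1-2\varepsilon(k-1)})$. Each edge of $G'$ has degree $o(D)$. Apply (T3) with degree parameter $D+2D^{2/3}$ to obtain $A_i$ inside this family. ∎

### 5.4 Completing the system

Let $\mathcal S$ be the event that (15), (E) and the conclusions of Theorem 7 and Lemma 10 all hold. It is determined by $\mathcal D$ and the auxiliary randomness, and it holds whp. So whp $\mathcal D$ satisfies $\mathbb P(\mathcal S\mid\mathcal D)\ge1/2$. Fix such a value of $\mathcal D$.

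On $\mathcal S$, choose $A_0$ as in Lemma 10. For $i=1,\dots,t-1$, apply Lemma 11 with fresh randomness to the uncovered part of $G_i$, obtaining $A_i$.

Let $L$ be the set of edges outside $\Gamma$ that are still uncovered. Then $L\subseteq G_t$, so $\Delta(L)\le2\alpha_tn\le n^{1-b}$. It is divisible, because $n$ is admissible and we have removed only edge-disjoint blocks. Theorem 7 gives a decomposition $A_t\subseteq P\cup W$ of $L\cup\Gamma$. Put $A'=A_1\cup\dots\cup A_t$. Then $A_0\cup A'$ is a Steiner system.

We now bound the spread of $A'$. Let $S$ be a packing. If $\mathcal S$ holds and $S\subseteq A'$, then there are partitions
$$S=S_1\sqcup\dots\sqcup S_{t-1}\sqcup S_P\sqcup S_W,\qquad\partial S_W=F\sqcup F',$$
with $F$ being $\ell^6\rho$-thin, such that:

1. $S_P\subseteq P$, $S_W\subseteq W$, and $P$ covers $F$;
2. all edges of $F'$ have level $t$, and all edges of $S_i$ have level $i$ or $i+1$;
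3. $S_i\subseteq A_i$ for $1\le i<t$.

Fix the partitions. The requirements in the first two items are mutually independent. Here we use that $S$ is a packing, so no block of $S_P$ contains an edge of $F$. Bound the covering of $F$ by Lemma 3(a). Bound the third item by Lemma 11, conditionally on the auxiliary data and the earlier packings. The probability for these partitions is at most
$$p_P^{|S_P|}\,p_W^{|S_W|}\,(2\ell^6\rho)^{|F|}\,\alpha_t^{|F'|}\prod_{i=1}^{t-1}\Big((2\alpha_i)^k\cdot\frac{8\alpha_i^{1/2-k}}d\Big)^{|S_i|}.$$
Summing over the partitions gives $\mathbb P(\mathcal S,\ S\subseteq A'\mid\mathcal D)\le\sigma^{|S|}$, where
$$\sigma=p_P+p_W(2\ell^6\rho+\alpha_t)^k+\frac{2^{k+3}}d\sum_{i=1}^{t-1}\alpha_i^{1/2}=O\Big(\frac{\ell^{-2\varepsilon}}d\Big).$$
The middle term is at most $\ell^{O(1)}\rho^{3/4}/d$, and the sum is dominated by its first term. So, conditional on $\mathcal D$ and $\mathcal S$, the set $A'$ is $2\sigma$-spread.

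No block of $A'$ contains a low edge, because $A_0$ covers all low edges. Given $\mathcal D$, the blocks containing no low edge lie in $\mathcal H_{p_-}$ independently, each with probability at least $p_--p_*\ge g/(2d)$. Moreover,
$$\frac{g/(2d)}{2\sigma\ell}=\Omega(\ell^{\varepsilon})\to\infty.$$
By (T1), whp $\mathcal H_{p_-}$ contains a possible value of $A'$.

A packing $A_0$ that completes this value to a Steiner system consists of special blocks and blocks of $\mathcal H_{p_*}$. Since $\tau>p_-$ whp, the whole system lies in $\mathcal H_\tau$ whp. This proves Theorem 1. ∎

## References

1. M. Delcourt, T. Kelly, L. Postle, *Thresholds for $(n,q,2)$-Steiner systems via refined absorption*, arXiv:2402.17858.
2. M. Delcourt, L. Postle, *Refined absorption: a new proof of the existence conjecture*, arXiv:2402.17855.
3. M. Delcourt, L. Postle, *Finding an almost perfect matching in a hypergraph avoiding forbidden submatchings*, arXiv:2204.08981.
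4. H. Finner, *A generalization of Hölder's inequality and some probability inequalities*, Ann. Probab. 20 (1992).
5. K. Frankston, J. Kahn, B. Narayanan, J. Park, *Thresholds versus fractional expectation-thresholds*, Ann. of Math. 194 (2021).
6. D. H. Gottlieb, *A certain class of incidence matrices*, Proc. Amer. Math. Soc. 17 (1966).
7. S. Glock, D. Kühn, A. Lo, D. Osthus, *The existence of designs via iterative absorption: hypergraph $F$-designs for arbitrary $F$*, Mem. Amer. Math. Soc. 284 (2023).
8. B. Haeupler, B. Saha, A. Srinivasan, *New constructive aspects of the Lovász local lemma*, J. ACM 58 (2011).
9. V. Jain, H. T. Pham, *Optimal thresholds for Latin squares, Steiner triple systems, and edge colorings*, arXiv:2212.06109.
10. A. Johansson, J. Kahn, V. Vu, *Factors in random graphs*, Random Structures Algorithms 33 (2008).
11. J. Kahn, *Hitting times for Shamir's problem*, Trans. Amer. Math. Soc. 375 (2022).
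12. D. Y. Kang, T. Kelly, D. Kühn, A. Methuku, D. Osthus, *Thresholds for Latin squares and Steiner triple systems: bounds within a logarithmic factor*, Trans. Amer. Math. Soc. 376 (2023).
13. P. Keevash, *The existence of designs*, arXiv:1401.3665.
14. P. Keevash, *The optimal edge-colouring threshold*, arXiv:2212.04397.
15. K. Marton, *A simple proof of the blowing-up lemma*, IEEE Trans. Inform. Theory 32 (1986).
16. E. Mossel, J. Niles-Weed, N. Sun, I. Zadik, *A second moment proof of the spread lemma*, arXiv:2209.11347.
17. A. Sah, M. Sawhney, M. Simkin, *Threshold for Steiner triple systems*, Geom. Funct. Anal. 33 (2023); arXiv:2204.03964.
18. M. Simkin, *$(n,k,k-1)$-Steiner systems in random hypergraphs*, arXiv:1711.01975.
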